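\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{teos}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{dhef}[teo]{Definition}
\newtheorem{exe}[teo]{Example}
\newtheorem{oss}[teo]{Remark}

\newcommand{\epsi}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shT}{\mathcal{T}}
\newcommand{\dia}{\mathcal{D}}
\newcommand{\de}{\partial}
\newcommand{\debar}{\overline{\partial}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\MC}{\operatorname{MC}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\GL}{\operatorname{GL}}
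\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Art}{\mathbf{Art}}

\begin{document}

\title[Holomorphic maps and Kuranishi spaces]{Deformations of holomorphic maps and transcendence of Kuranishi spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reduce the deformations of a finite diagram of holomorphic maps to those of a single compact complex manifold, and use this to realize Poincar\'e series of Schottky groups in the equations of Kuranishi spaces. As a consequence, for every $d$ there is a compact complex manifold, of dimension independent of $d$, whose Kuranishi space cannot be defined, in any formal coordinates, by superpositions of differentially algebraic functions and arbitrary functions of $d$ variables.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies which equations occur in the deformation theory of compact complex manifolds and of holomorphic maps between them.

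The deformations of a compact complex manifold $X$ are controlled by a differential graded Lie algebra (DGLA), the Kodaira-Spencer algebra. The deformations of a holomorphic map were studied by E.~Horikawa \cite{Ho} and Z.~Ran \cite{Ra}, and a DGLA controlling them was constructed by D.~Iacono \cite{Ia}. In both cases the Maurer-Cartan equation is quadratic, but it has infinitely many unknowns. Passing to cohomology replaces it with finitely many power series in finitely many variables. For a manifold, these are the equations of the Kuranishi space \cite{Ku}, and one would like to know what kind of series they are.

R.~Vakil \cite{Va}, starting from Mn\"ev's universality theorem \cite{Mn}, proved that every singularity of finite type over $\Z$ is a Kuranishi space, up to smooth factors. In the introduction of \cite{Va} he asked for examples of deformation spaces which are not of this form. Non algebraic germs do exist: H.~Whitney \cite{Wh} obtained one from five sheets through a curve whose two cross ratios satisfy a transcendental relation. Thus, one may look for a supply of special functions, such as exponentials, periods or modular functions, which is large enough to describe all Kuranishi spaces.

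\smallskip

We prove that no finite supply is enough, even together with all differentially algebraic functions.

We say that a formal power series $f$ has \emph{type $\le d$} if the field generated over $\C$ by the partial derivatives of $f$ of order $\le N$ has transcendence degree $O(N^d)$. The series of type $\le0$ are the differentially algebraic ones; they include algebraic, exponential, elliptic, modular and $D$-finite functions. Every series in $d$ variables has type $\le d$, and the series of type $\le d$ are closed under arithmetic operations, derivatives, composition and implicit functions (Lemma~\ref{lem closure}). A germ has type $\le d$ if, up to smooth factors and formal isomorphism, it can be defined by series of type $\le d$. Our main result is the following (Theorem~\ref{teo main}).

\begin{teos}[A]
For every $d\ge0$ and every $n\ge51$, there exists a compact connected complex manifold of dimension $n$ whose Kuranishi space does not have type $\le d$.
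\end{teos}

In particular, the deformations of these manifolds are controlled neither by a finite dimensional DGLA, nor by a finite dimensional $L_\infty$-algebra with differentially algebraic Maurer-Cartan equation (Corollary~\ref{cor Linf}).

\smallskip

The equations of our examples are explicit. Let $\Gamma\subset\GL_4(\C)$ be a Schottky group with generators $\gamma_1,\dots,\gamma_k$, and represent lines of $\PP^3$ by $4\times2$ matrices. Put
$$
G(\ell,\ell')=\sum_{w\in\Gamma}\frac1{\det(\ell\,|\,w\ell')},\qquad
\Psi_k=\frac{G(\ell_0,\ell_0')\,G(\ell_1,\ell_1')}{G(\ell_1,\ell_0')\,G(\ell_0,\ell_1')}.
$$
The function $\Psi_k$ of the $k$ generators and of the four lines is holomorphic on an open subset of $\C^{16k+32}$, whose points we call admissible (Section~\ref{sez schottky}). Murphy's law extends to these functions (Theorem~\ref{teo universal}).

\begin{teos}[B]
Consider a germ of complex space defined by polynomial equations with rational coefficients and by equations $x_{j_0}=\Psi_k(x_{j_1},\dots,x_{j_{16k+32}})$, each taken at an admissible point. Up to smooth factors, it is the Kuranishi space of a compact complex manifold.
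\end{teos}

To prove it, we show that the deformations of any finite diagram of holomorphic maps agree, up to smooth factors, with those of one manifold (Theorem~\ref{teo diagram}). Then, we build a diagram whose deformations are parametrized by the graph of $\Psi_k$ (Proposition~\ref{prop graph}). Here we use M.~Nori's compact quotients of domains of $\PP^3$ \cite{No} and M.~Atiyah's description of Green's functions by cohomology classes attached to lines \cite{At}.

Finally, for $k\ge2$, we show that $\Psi_k$ satisfies no algebraic partial differential equation with respect to the scale factors of the $k$ generators (Proposition~\ref{prop transc}), and we use Whitney's device to turn this into a property of a singularity. The idea of excluding superpositions by counting derivatives goes back to the work of D.~Hilbert and A.~Ostrowski on Hilbert's thirteenth problem \cite{Os}.

\smallskip

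Our manifolds are not K\"ahler, and we do not decide whether the Kuranishi space of a K\"ahler or projective manifold is always algebraic. We have not tried to lower the bound $51$.

\section{Notation}

The ground field is $\C$. Manifolds and submanifolds are complex, compact and connected, unless we say otherwise. We write $\Theta_X$ for the tangent sheaf and $N_Z$ for the normal bundle of a submanifold $Z$.

We denote by $\Art$ the category of local Artinian $\C$-algebras $(A,m_A)$ with residue field $\C$. A subscript $A$ indicates a deformation over $\Spec(A)$.

Two complete local $\C$-algebras $R$ and $R'$ are \emph{stably isomorphic} if
$$
R[[u_1,\dots,u_a]]\cong R'[[v_1,\dots,v_b]]
$$
for some $a$ and $b$. By Artin's approximation theorem \cite{Ar}, two analytic germs with stably isomorphic completions are isomorphic up to smooth factors.

We write $[z]$ for the point of projective space defined by a vector $z$. Local sections of $\shO_{\PP^3}(m)$ are homogeneous functions of degree $m$ on $\C^4$, so $\GL_4(\C)$ acts on $\shO_{\PP^3}(m)$ by pull-back. The affine coordinate of $\PP^1$ is $t=t_1/t_0$.

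\section{Background}

We refer to \cite{Ma} and \cite{Sc} for deformation functors. A morphism $\mathcal F\to\mathcal G$ of functors on $\Art$ is \emph{smooth} if $\mathcal F(A')\to\mathcal F(A)\times_{\mathcal G(A)}\mathcal G(A')$ is surjective for every surjection $A'\to A$. The functors of deformations of finitely many manifolds, submanifolds and maps that we consider satisfy Schlessinger's conditions, and so they have hulls. The hull of $\Def_X$ is the completed local ring of the Kuranishi space of $X$. We use two standard facts.

\begin{enumerate}
\item[(F1)] If $\mathcal F\to\mathcal G$ is smooth, then the hull of $\mathcal F$ is a power series ring over the hull of $\mathcal G$.
\item[(F2)] For locally trivial deformations, the automorphisms, liftings and obstructions along a small extension are described by $H^0$, $H^1$ and $H^2$ of the sheaf of infinitesimal automorphisms. A morphism of two such problems which is bijective on $H^0$ and $H^1$ and injective on $H^2$ is an equivalence of the groupoids of deformations over every $A\in\Art$.
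\end{enumerate}
The second fact follows by induction on the length of $A$; compare \cite[Theorem~2.4]{GM}.

\begin{dhef}
A \emph{configuration} consists of a manifold $W$, a finite family of submanifolds $Z_i$ (repetitions are allowed), and a set of pairs $(i,j)$, $i\ne j$, such that $Z_i\subset Z_j$. A deformation of it is a deformation $W_A$ with flat deformations $Z_{i,A}\subset W_A$, such that $Z_{i,A}\subset Z_{j,A}$ for the prescribed pairs.
\end{dhef}

\begin{lem}\label{lem products}
\begin{enumerate}
\item Let $X_1,\dots,X_m$ be manifolds and let $\Sigma_a\subset X_a$ be a finite set on which no non zero vector field of $X_a$ vanishes. The deformations of $\prod X_a$, with the submanifolds $\pr_a^{-1}(x)$ for $x\in\Sigma_a$, are equivalent to the $m$-tuples of deformations of the pairs $(X_a,\Sigma_a)$.
\item Let $\Sigma\subset\PP^r$ consist of $r+2$ points in general position. The deformations of $W\times\PP^r$, with the submanifolds $W\times\{x\}$ for $x\in\Sigma$, are equivalent to the deformations of $W$.
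\item Every deformation of a product $Z\times Z'$ of submanifolds inside $W_A\times_AW'_A$ is, in a unique way, a product $Z_A\times_AZ'_A$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) the submanifolds are disjoint or transverse, so the deformations are locally trivial, with sheaf $\bigoplus_a\pr_a^*(I_{\Sigma_a}\Theta_{X_a})$. Since $H^0(I_{\Sigma_a}\Theta_{X_a})=0$, the K\"unneth formula and (F2) apply. The same argument proves (2), because $I_\Sigma\Theta_{\PP^r}$ has no cohomology. For (3), the map $H^i(N_Z)\oplus H^i(N_{Z'})\to H^i(N_{Z\times Z'})$ is bijective for $i=0$ and injective for $i=1$, and we conclude by induction on small extensions.
\end{proof}

When there are no $S_i$, the next lemma is the classical stability of blow-ups (see \cite{Ho}).

\begin{lem}\label{lem blowup}
Let $T\subset W$ be a disjoint union of submanifolds $T_e$ of codimension at least $2$, and let $S_1,\dots,S_m$ be submanifolds which are pairwise disjoint outside $T$. Assume that each $T_e$ either meets no $S_i$, or meets exactly two of them, is properly contained in both and, in a neighbourhood of $T_e$, is their scheme theoretic intersection. Let $\beta:\widetilde W\to W$ be the blow-up of $T$.

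Then the strict transforms $\widetilde S_i$ are smooth and disjoint, and blowing up is an equivalence between the deformations of $(W;T_e,S_i)$, with the above inclusions, and those of $(\widetilde W;\widetilde S_i)$. Moreover, every deformation of the map $\beta$ is the blow-up of its target along a deformation of $T$.
\end{lem}

\begin{proof}
Near a point of $T_e\subset S_i\cap S_j$ there are groups of coordinates $(x,u,v,w)$ in which the ideals of $T$, $S_i$, $S_j$ are $I_T=(u,v,w)$, $I_i=(v,w)$, $I_j=(u,w)$. This gives the first assertion. In a deformation, we still have $I_i+I_j=I_T$, by flatness and Nakayama's lemma. The exact sequence
$$
0\to\shO/(I_i\cap I_j)\to\shO/I_i\oplus\shO/I_j\to\shO/I_T\to0
$$
shows that $I_i\cap I_j$ defines a flat deformation of $S_i\cup S_j$. Lifting $w$ to $I_i\cap I_j$, $v$ to $I_i$ and $u$ to $I_j$, we see that the deformation is locally trivial.

Let $\shT$ and $\widetilde\shT$ be the sheaves of vector fields tangent to the two configurations. By (F2), it is enough to prove that $R\beta_*\widetilde\shT=\shT$. We have
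$$
0\to\widetilde\shT\to\Theta_{\widetilde W}\to\bigoplus_iN_{\widetilde S_i}\to0 .
$$
The cokernel of $\Theta_{\widetilde W}\to\beta^*\Theta_W$ is the universal quotient of $N_T$ on the exceptional divisor $D$. Hence $R\beta_*\Theta_{\widetilde W}$ is the sheaf $\Theta_W(-\log T)$ of vector fields tangent to $T$. Moreover, $N_{\widetilde S_i}=\beta^*N_{S_i}(-D)$, so $R\beta_*N_{\widetilde S_i}=I_TN_{S_i}$. The map $\Theta_W(-\log T)\to\bigoplus I_TN_{S_i}$ has kernel $\shT$. It is surjective, since $I_TN_{S_i}$ is generated by the fields $u\de_v$ and $u\de_w$, which vanish on $S_j$. Thus $R\beta_*\widetilde\shT=\shT$.

Finally, let $\widetilde W_A\to W_A$ be a deformation of $\beta$. By the case $m=0$, its source is a blow-up $\beta':\widetilde W_A\to W'_A$. Since $\beta'_*\shO_{\widetilde W_A}=\shO_{W'_A}$, the given map factors through a map $W'_A\to W_A$. This deforms the identity, and so it is an isomorphism.
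\end{proof}

\section{Deformation functor of a diagram of holomorphic maps}

\begin{dhef}
A \emph{diagram} $\dia$ consists of finitely many manifolds $X_a$ (the vertices), finitely many holomorphic maps between them (the arrows), and finitely many equalities which hold between composites of arrows (the relations). Identity maps count as composites, and distinct arrows may be equal as maps.

A deformation of $\dia$ over $A$ consists of deformations of all vertices and of all arrows, such that the relations hold over $A$. We denote by $\Def(\dia)$ the functor of isomorphism classes of deformations.
\end{dhef}

For one arrow $f:X\to Y$ and no relations, this is the functor $\Def(f)$ of \cite{Ia}.

\begin{lem}\label{lem configuration}
Given a configuration in $W$ and an integer $r\ge3$, there exists a manifold $X$ of dimension $\dim W+r$ and a smooth morphism from $\Def_X$ to the deformation functor of the configuration.
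\end{lem}

\begin{proof}
Choose distinct points $p_e\in\PP^r$, one for each prescribed pair $e=(i,j)$. Choose smooth rational curves $\Lambda_i\subset\PP^r$ such that:
\begin{itemize}
\item[-] for $e=(i,j)$, exactly $\Lambda_i$ and $\Lambda_j$ pass through $p_e$, with distinct tangents;
\item[-] the curves have no other intersections;
\item[-] $H^1(\Lambda_i,N_{\Lambda_i}(-\sum_{p_e\in\Lambda_i}p_e))=0$.
\end{itemize}
Since $r\ge3$, general maps $\PP^1\to\PP^r$ of large degree $b$ through the prescribed points are embeddings with the first two properties. The third one holds because $N_{\Lambda_i}$ is a quotient of $\shO_{\PP^1}(b)^{r+1}$. Choose $\Sigma\subset\PP^r$ as in Lemma~\ref{lem products}(2), disjoint from the curves.

In $W\times\PP^r$, put $S_i=Z_i\times\Lambda_i$ and $T_e=Z_i\times\{p_e\}$, for $e=(i,j)$. Blow up the $T_e$ and $W\times\Sigma$, and then the strict transforms of the $S_i$, which have codimension at least $r-1\ge2$. Let $X$ be the result. Applying Lemma~\ref{lem blowup} twice, we see that $\Def_X$ is the deformation functor of $(W\times\PP^r;W\times\Sigma,T_e,S_i)$, with the inclusions $T_e\subset S_i$ and $T_e\subset S_j$.

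By Lemma~\ref{lem products}, such a deformation has ambient space $W_A\times\PP^r$ and submanifolds $Z_{i,A}\times_A\Lambda_{i,A}$ and $Z'_{e,A}\times_Ap_{e,A}$. The inclusions say that $Z'_{e,A}=Z_{i,A}\subset Z_{j,A}$, and that $p_{e,A}$ lies on $\Lambda_{i,A}$ and $\Lambda_{j,A}$. Therefore, $\Def_X$ is the product of the functor of the given configuration and of the functor of embedded deformations of the curves and points, with their incidences. The second factor is smooth: we lift the points first, and then the curves, using the third property.
\end{proof}

\begin{teo}\label{teo diagram}
Let $\dia$ be a diagram with vertices $X_a$, and let $n\ge3\sum_a\dim X_a+3$. Then there exists a manifold $X$ of dimension $n$ and a smooth morphism $\Def_X\to\Def(\dia)$.
\end{teo}

\begin{proof}
Adding composites as new arrows, we can assume that every relation has the form $f\circ g=h$. We also add an identity arrow $\iota$ at each vertex, with the relations $f\circ\iota=f$ and $\iota\circ f=f$ for all arrows $f$. The relation $\iota\circ\iota=\iota$ forces $\iota$ to remain the identity, so the functor does not change.

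Let $W=(\prod_aX_a)^3$, with coordinates $x_a^i\in X_a$, $i=1,2,3$. Consider the configuration formed by:
\begin{itemize}
\item[-] the submanifolds of Lemma~\ref{lem products}(1), for all the factors of $W$;
\item[-] the graphs $Z_f^{ij}=\{x^j_b=f(x^i_a)\}$, for each arrow $f:X_a\to X_b$ and $i<j$;
\item[-] for each relation $f\circ g=h$, the submanifold $Z_g^{12}\cap Z_f^{23}$, with its inclusions in $Z_g^{12}$, $Z_f^{23}$ and $Z_h^{13}$.
\end{itemize}
By Lemma~\ref{lem products}, in a deformation $W_A$ is a product of deformations $X^i_{a,A}$ with marked points, and $Z^{ij}_{f,A}$ is defined by a deformation $f^{ij}:X^i_{a,A}\to X^j_{b,A}$ of $f$. The intersection $Z^{12}_{g,A}\cap Z^{23}_{f,A}$ is flat over $A$, so the prescribed inclusions say exactly that $f^{23}\circ g^{12}=h^{13}$.

Identify the three deformations of $X_a$ by means of $\iota^{12}$ and $\iota^{23}$. The relations involving $\iota$ become $f^{12}=f^{13}=f^{23}$. Thus, a deformation of the configuration is a deformation of $\dia$ together with deformations of finitely many points of the vertices. Forgetting these points is a smooth morphism, and we conclude by Lemma~\ref{lem configuration}.
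\end{proof}

\section{Schottky threefolds}\label{sez schottky}

\subsection{The threefold $M$ and the function $\Psi_k$}

Fix $k\ge1$, and let $a,b$ run over $\pm1,\dots,\pm k$. Choose $2$-dimensional subspaces $V_a\subset\C^4$ with $\C^4=V_a\oplus V_{-a}$, automorphisms $\alpha_a$ of $V_a$, and $\epsi>0$. Writing $z=z_a+z_{-a}$, put
$$
\gamma_a=\epsi^{-1}\alpha_a\oplus\epsi\,\alpha_{-a}^{-1},\qquad
U_a=\{[z]\in\PP^3\ :\ |\alpha_{-a}z_{-a}|\le\epsi|z_a|\}.
$$
Then $\gamma_{-a}=\gamma_a^{-1}$, and $\gamma_a$ maps the complement of the tube $U_{-a}$ onto the interior of $U_a$. Let $\ell_0,\ell_1,\ell_0',\ell_1'$ be $4\times2$ matrices of rank $2$; we use the same symbols for the corresponding lines.

\begin{dhef}
The point $s=(\gamma_1,\dots,\gamma_k,\ell_0,\ell_1,\ell'_0,\ell'_1)\in\C^{16k+32}$ is a \emph{Schottky datum} if the $2k$ tubes and the four lines are pairwise disjoint, and there exists $C>1$ such that $2kC^9\epsi^2<1$ and, for every $a$,
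$$
\|\gamma_a\|<\frac C\epsi,\qquad|\det\gamma_a|<C,\qquad|\gamma_az|>\frac{|z|}{C\epsi}\quad\text{for }[z]\in U_b,\ b\ne-a .
$$
\end{dhef}

If the lines $\PP(V_a),\ell_i,\ell'_j$ are pairwise disjoint, these conditions hold for all small $\epsi$. Schottky data form an open set. Indeed, $V_a$ and $V_{-a}$ are the sums of the generalized eigenspaces of $\gamma_a$ outside and inside the unit circle, so they vary continuously with $\gamma_a$.

Let $\Gamma$ be the group generated by the $\gamma_a$, and let $F$ be the complement of the interiors of the tubes. The usual ping-pong argument (see \cite{No}) shows that $\Gamma$ is free, and that the complement of $F_N=\bigcup_{|w|\le N}wF$ is the union of the interiors of the tubes $wU_b$, where $w\gamma_b$ is a reduced word of length $N+1$. The group acts freely and properly on the open set $\Omega=\bigcup F_N$, with fundamental domain $F$. Thus,
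$$
M=\Omega/\Gamma
$$
is a compact threefold, and $\shO_{\PP^3}(-2)$ descends to a line bundle $\shL$ on $M$. Rescaling the $\gamma_i$ leaves $M$ unchanged, but twists $\shL$ by a flat line bundle.

There is $c>0$ such that, for every word $w$ of length $N$ and every $[z]\in F$,
\begin{equation}\label{eq estimate}
|wz|\ge c\,(C\epsi)^{-N}|z|,\qquad\|w\|\le(C/\epsi)^N,\qquad|\det w|\le C^N .
\end{equation}
For $w\ne1$ the line $w\ell'_j$ lies in one of the tubes, so $|\det(\ell_i|w\ell_j')|$ is at least a positive constant times $(C\epsi)^{-2N}$. Therefore, the series $G(\ell_i,\ell'_j)$ of the Introduction converge locally uniformly in $s$. We call a Schottky datum \emph{admissible} if the four sums $G(\ell_i,\ell'_j)$ are non zero. The function $\Psi_k$ is holomorphic on the open set of admissible points.

\begin{exe}
Let $k=1$ and $\gamma_1=\lambda^{-1/2}\operatorname{diag}(1,1,p,q)$. If $\ell$ has columns $e_1+e_3$, $e_2+e_4$ and $\ell'$ has columns $e_1+xe_3$, $e_2+ye_4$, then
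$$
G(\ell,\ell')=\sum_{n\in\Z}\frac{\lambda^n}{(1-xp^n)(1-yq^n)}.
$$
\end{exe}

\begin{lem}\label{lem sum}
Let $\psi$ be a continuous covariant tensor field on $\PP^3$ of order at most $3$, with values in $\shO(-m)$ or $\shO(-m)\otimes\det$, where $m\ge2$. Then $\sum_{w\in\Gamma}\sup_F|w^*\psi|$ is bounded by a constant times $\sup|\psi|$.
\end{lem}

\begin{proof}
In the Fubini-Study metric, the differential of $w$ at $[z]\in F$ has norm at most $\|w\||z|/|wz|\le c^{-1}C^{2N}$. Since $C\epsi<1$, by (\ref{eq estimate}) a word of length $N$ contributes at most a constant times $(C^6\cdot C^2\epsi^2\cdot C)^N\sup|\psi|$. There are at most $(2k)^N$ such words.
\end{proof}

\begin{lem}\label{lem lines}
For each point of $\Omega$, almost every line through it is contained in $\Omega$. Almost every line of $\PP^3$ is contained in $\Omega$.
\end{lem}

\begin{proof}
Let $w\gamma_b$ be reduced of length $N+1$, let $e,f$ be an orthonormal basis of $V_b$, and let $[y]\in U_b$. The matrix $w$ expands all vectors over $U_b$ by a factor at least $(C\epsi)^{-N}$, while $\|\wedge^3w\|=|\det w|\,\|w^{-1}\|\le(C^2/\epsi)^N$. Hence, the sine of the distance from $[wy]$ to the line $\PP(wV_b)$ is
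$$
\frac{|wy\wedge we\wedge wf|}{|wy|\,|we\wedge wf|}\le(C^5\epsi^2)^N=:\delta_N .
$$
For large $N$, the tubes $wU_b$ stay outside a fixed neighbourhood of the given point. So the projection from this point maps $\PP^3\setminus\Omega$ into the $O(\delta_N)$-neighbourhood of at most $(2k)^{N+1}$ lines of $\PP^2$. This set has volume $O((2k)^N\delta_N^2)$, which tends to zero. This proves the first claim and shows that $\Omega$ has full measure. The second claim follows by Fubini's theorem.
\end{proof}

\subsection{Deformations of $M$}

Liftings of $\gamma_1,\dots,\gamma_k$ to $\GL_4(A)$ act on $\Omega\times\Spec(A)$ and on $\shO(-2)$, and define a deformation of the pair $(M,\shL)$. We call such a presentation of a deformation a \emph{uniformization}. Related results on Schottky manifolds, also based on extension across the limit set, can be found in \cite{La}, \cite{SV} and \cite{MO}. We give a direct proof of what we need.

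\begin{lem}\label{lem uniformization}
We have $H^0(M,\shL)=H^1(M,\shL)=0$, and every deformation of $(M,\shL)$ over $A\in\Art$ has a uniformization.
\end{lem}

\begin{proof}
The group $H^0(M,\shL)$ vanishes since $\shL$ is negative on lines. Let $\shE$ be one of $\shO$, $\shO(-2)$, $\Theta_{\PP^3}$. A class in $H^1(M,\shE)$ is represented by a smooth, invariant, $\debar$-closed $(0,1)$-form $\phi$ on $\Omega$ with values in $\shE$. For a $(3,2)$-form $\psi$ on $\PP^3$ with values in $\shE^\vee$, put
$$
\langle\widetilde\phi,\psi\rangle=\sum_w\int_{wF}\phi\wedge\psi=\sum_w\int_F\phi\wedge w^*\psi .
$$
The canonical bundle is $\shO(-4)\otimes\det$, so Lemma~\ref{lem sum} applies to $\psi$, and $\widetilde\phi$ is an invariant current on $\PP^3$ extending $\phi$. If $\psi$ is a $(3,1)$-form, Stokes' theorem gives
$$
\Big|\int_{F_N}\phi\wedge\debar\psi\Big|=\Big|\int_{\de F_N}\phi\wedge\psi\Big|\le\text{const}\cdot\sum_{|w|=N}\sup_F|w^*\psi|,
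$$
which tends to zero by the same lemma. Thus $\debar\widetilde\phi=0$.

Since $H^1(\PP^3,\shE)=0$, we have $\widetilde\phi=\debar u$ for a distribution $u$, which is smooth on $\Omega$. Each $w^*u-u$ is a $\debar$-closed distribution on $\PP^3$, hence a global holomorphic section. Therefore, the natural map
$$
H^1(\Gamma,H^0(\PP^3,\shE))\to H^1(M,\shE)
$$
is surjective. For $\shE=\shO(-2)$, this gives $H^1(M,\shL)=0$. For $\shE=\Theta_{\PP^3}$, it says that every first order deformation of $M$ is obtained by deforming the generators. For $\shE=\shO$, it says that any two extensions of $\shL$ to it differ by a rescaling of the generators. So the morphism from the unobstructed functor of liftings of the generators to the deformation functor of $(M,\shL)$ is surjective on tangent spaces. It is then smooth, and hence surjective.
\end{proof}

\subsection{Green classes}

From now on $s$ is admissible. The four lines lie in the interior of $F$, so they are disjoint submanifolds of $M$. Let $\beta:Y\to M$ be the blow-up of $\ell_0\cup\ell_1$, with exceptional divisors $D_0,D_1$, and put
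$$
\shN=\beta^*\shL\,(2D_0+2D_1).
$$
This bundle has degree $-2$ on $\ell_0'$, on $\ell_1'$ and on the fibres of $D_i\to\ell_i$. Hence its $H^1$ on each of these curves is one dimensional. The next lemma is a version of Atiyah's construction \cite{At}.

\begin{lem}\label{lem green}
The space $H^1(Y,\shN)$ has a basis $\eta_0,\eta_1$ such that $\eta_i$ restricts to zero on $D_{1-i}$, and to a generator on the fibres of $D_i$, on $\ell'_0$ and on $\ell'_1$. For any such basis,
\begin{equation}\label{eq cross}
\frac{\eta_0|_{\ell_0'}}{\eta_1|_{\ell_0'}}\cdot\frac{\eta_1|_{\ell_1'}}{\eta_0|_{\ell_1'}}=\Psi_k(s).
\end{equation}
Let $s_A\in A^{16k+32}$ be a lifting of $s$, and let $(Y_A,\shN_A)$ be the corresponding deformation. Then $H^1(Y_A,\shN_A)$ has generators $\eta_0,\eta_1$, compatible with change of $A$, with the same properties and with $\Psi_k(s_A)$ in (\ref{eq cross}).
\end{lem}

\begin{proof}
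We have $\beta_*\shN=\shL$ and $R^1\beta_*\shN=\bigoplus_i\shL\otimes\det N_{\ell_i}=\shO_{\ell_0}\oplus\shO_{\ell_1}$. Since $H^1(M,\shL)=0$, a class in $H^1(Y,\shN)$ is determined by its restrictions to one fibre of $D_0$ and one fibre of $D_1$. In particular, $\dim H^1(Y,\shN)\le2$.

Write $\ell_i=\{u=v=0\}$, with $u,v$ linear forms, and consider the $\debar$-closed form with values in $\shO(-2)$
$$
\omega_i=\frac{\bar u\,d\bar v-\bar v\,d\bar u}{(|u|^2+|v|^2)^2}.
$$
In the chart $v=u\tau$ of the blow-up it equals $u^{-2}(1+|\tau|^2)^{-2}d\bar\tau$. So it is smooth as a form with values in $\shO(-2)(2D_i)$, and it generates the cohomology of the fibres of $D_i$. Put $\eta_i=\sum_ww^*\omega_i$. For $w\ne1$, the set $wF$ lies in the tubes, where $\omega_i$ is bounded. By Lemma~\ref{lem sum}, the series converges uniformly to a continuous form on $Y$ with values in $\shN$. Locally, each term has a $\debar$-primitive, with a uniform estimate in the supremum norm. Hence $\eta_i$ defines a cohomology class, whose restrictions can be computed term by term. A term without pole along a centre vanishes on the corresponding divisor, as a form with values in $\shN$. This gives the restrictions to $D_0$ and $D_1$, and shows that $\eta_0,\eta_1$ is a basis.

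Parametrize $\ell_j'$ by the columns of its matrix, and identify $H^1(\PP^1,\shO(-2))$ with $\C$ by integration against $t_0dt_1-t_1dt_0$. The integral of $\omega_i\wedge(u\,dv-v\,du)$ is the same non zero number on all lines disjoint from $\ell_i$. On $w\ell'_j$, the form $u\,dv-v\,du$ is $\det(\ell_i|w\ell_j')(t_0dt_1-t_1dt_0)$, up to a factor which depends only on $i$. Thus $\eta_i|_{\ell'_j}=c_iG(\ell_i,\ell_j')$ with $c_i\ne0$, and (\ref{eq cross}) follows. The basis is unique up to scalars, which do not affect (\ref{eq cross}).

Over a small ball $S$ of admissible points, the $(Y,\shN)$ form a holomorphic family with $h^1=2$. By Grauert's theorem, the spaces $H^1(Y,\shN)$ form a vector bundle on $S$. The restrictions to $D_i$ and to $\ell_j'$ are holomorphic surjections onto line bundles. So $\eta_0,\eta_1$ can be chosen as classes on the total space, and the stated identities hold over $S$, since they hold at each point. We pull these classes back along $s_A:\Spec(A)\to S$. They restrict to a basis on the closed fibre, and so they generate $H^1(Y_A,\shN_A)$, by induction on the length of $A$.
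\end{proof}

\section{Diagrams with prescribed equations}

All the diagrams of this section contain a point $*$, the vertex $\PP^1$, the arrow $\PP^1\to*$ and three arrows $0,1,\infty:*\to\PP^1$. In a deformation, these three arrows identify the deformed line with $\PP^1\times\Spec(A)$. We call \emph{scalar} an arrow $*\to\PP^1$ with finite value. A deformation of a scalar is then an element of $A$ lifting its value.

\subsection{Algebraic conditions}

The following is a variant of von Staudt's constructions, which also underlie \cite{Mn} and \cite{Va}.

\begin{lem}\label{lem staudt}
Let $x_1,\dots,x_r$ be scalars of a diagram. Without changing the vertices or the deformations, we can adjoin a scalar equal to any quotient of polynomials in $\Q[x_1,\dots,x_r]$ whose denominator has non zero value. Hence we can impose on the deformations any finite set of polynomial equations over $\Q$ which hold for the values of the $x_i$.
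\end{lem}

\begin{proof}
Let $c,d$ be scalars with distinct values. An automorphism $\alpha$ of $\PP^1$, with the relations $\alpha(\infty)=\infty$, $\alpha(0)=c$, $\alpha(1)=d$, extends uniquely to every deformation. The relation $\alpha(b)=e$ says that $e=c+(d-c)b$, and it determines either of $b,e$ from the other. So we can adjoin $1-b$, and also $db$ and $b/d$ if $d$ has non zero value.

The relation $1-b=b$ defines the scalar $1/2$. From it we get $2$, $-1$, and so $-b$ and $b\pm1$ for all $b$. If $c$ has non zero value, then $c+b=c(1+b/c)$. Otherwise, we use $c+b=((c+1)+b)-1$ and $cb=(c+1)b-b$. Finally, a polynomial equation is a relation between a scalar and the arrow $0$.
\end{proof}

Suppose now that $M$ is a vertex. The arrows from $*$ or $\PP^1$ to $M$ that we use are given with a lifting to $\Omega$, which is a point or a linear map. Given a uniformization of $M_A$, the deformed arrow has a unique lifting extending the given one. It is an $A$-point of $\PP^3$ or a linear map over $A$.

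\begin{lem}\label{lem tie}
Consider finitely many points $z\in\Omega$, each lifting an arrow $*\to M$; the same arrow may occur with several liftings. For each $z$, let $\zeta$ be a vector of four scalars whose value spans $z$. We can add arrows and relations, so that the following hold.
\begin{enumerate}
\item Given a deformation of the new diagram, any uniformization can be conjugated, by a matrix congruent to $1$ modulo $m_A$, so that $z_A=[\zeta_A]$ for all $z$ and the added arrows are given by fixed rational formulas in the $\zeta_A$.
\item If a deformation of the old diagram has a uniformization with $z_A=[\zeta_A]$ for all $z$, these formulas extend it to the new diagram.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e_0,\dots,e_3$ be a basis of $\C^4$ in which every $z$ has the form $[e_0+a_1e_1+a_2e_2+a_3e_3]$, with $a_1a_2a_3\ne0$. For $I\subset\{1,2,3\}$, put $z_I=e_0+\sum_{i\in I}a_ie_i$. Consider the three axes $\varphi_i(t)=[e_0+te_i]$ and, for each $z$, the six lines
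$$
\varphi_{I,i}(t)=[z_I+te_i],\qquad(I,i)=(1,2),\ (2,1),\ (1,3),\ (3,1),\ (12,3),\ (13,2).
$$
Each of these nine lines depends on the basis equivariantly under the stabilizer of $z$ in $\GL_4(\C)$. This group is transitive on the lines through $z$, and on the other lines. So, by Lemma~\ref{lem lines}, all our lines are contained in $\Omega$ for almost every basis. The condition is open, and we choose such a basis in $\Q^4$.

By Lemma~\ref{lem staudt}, we adjoin the affine coordinates $a_i$ of $\zeta$ as scalars. We add the above lines and the points $[e_i]$, $[z_I]$ as arrows to $M$, with $[z_{123}]=z$. The relations are $\varphi_i(0)=[e_0]$, $\varphi_i(\infty)=[e_i]$, $\varphi_i(a_i)=[z_i]$ and
$$
\varphi_{I,i}(0)=[z_I],\qquad\varphi_{I,i}(\infty)=[e_i],\qquad\varphi_{I,i}(a_i)=[z_{I\cup\{i\}}];
$$
only the points which occur in them are added. Then (2) is clear.

In a deformation, the axes are $[e_0'+te_i']$ for a basis $e'$ of $A^4$ lifting $e$. After a conjugation, $e'=e$. Then $\varphi_{1,2}(t)=[z_1+ute_2]$ and $\varphi_{2,1}(t)=[z_2+u'te_1]$, for units $u,u'$. Since $a_1,a_2$ are units, the equality $\varphi_{1,2}(a_2)=\varphi_{2,1}(a_1)$ gives $u=u'=1$. The same argument applies to $\varphi_{1,3},\varphi_{3,1}$, and then to $\varphi_{12,3},\varphi_{13,2}$. This proves (1).
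\end{proof}

We say that $z$ is \emph{tied} to $\zeta$. If the points $\varphi(0),\varphi(\infty),\varphi(1)$ of a line $\varphi$ are tied to $\zeta,\zeta',\zeta+\zeta'$, then $\varphi_A(t)=[\zeta_A+t\zeta'_A]$; we say that $\varphi$ is tied to the matrix $(\zeta|\zeta')$.

\subsection{The graph of $\Psi_k$}

\begin{prop}\label{prop graph}
Let $s^0\in\C^{16k+32}$ be admissible. There exists a diagram $\dia$, with six vertices whose dimensions add up to $16$, containing a tuple $s$ of scalars with value $s^0$ and a scalar $h$, such that $(s,h)$ defines a smooth morphism from $\Def(\dia)$ to the functor
$$
A\longmapsto\{(s_A,h_A)\ :\ s_A\equiv s^0\bmod m_A,\ h_A=\Psi_k(s_A)\}.
$$
\end{prop}

\begin{proof}
Let $M,Y,\shN,\eta_0,\eta_1$ be associated with $s^0$. Put $B=Y\times\PP^1$ and $\shN(1)=\shN\boxtimes\shO(1)$. Then $H^0(B,\shN(1))=0$ and $H^1(B,\shN(1))=H^1(Y,\shN)\otimes H^0(\shO(1))$. Consider the class
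$$
\eta(t)=a_0\,t\,\eta_0+a_1\,\eta_1,
$$
where the non zero constants $a_0,a_1$ are chosen so that $\eta(1)|_{\ell_0'}=0$. It defines a torsor under $\shN(1)$. Adding a section at infinity $\sigma$, we get a $\PP^1$-bundle $\pi:Q\to B$. By a \emph{finite lifting} of a map $\PP^1\to B$ we mean a lifting to $Q\setminus\sigma(B)$. It exists if and only if the pull-back of $\eta$ vanishes.

The vertices of $\dia$ are $*,\PP^1,M,Y,B,Q$, of dimensions $0,1,3,3,4,5$. We start with the arrows $\beta$, $\pi$, $\sigma$, the two projections of $B$, the relation $\pi\sigma=\mathrm{id}$, and the scalars $s=(\gamma_i,\ell_i,\ell'_j)$ and $h$, with values $s^0$ and $\Psi_k(s^0)$.

In a deformation, $B_A=Y_A\times\PP^1$ and, by Lemma~\ref{lem blowup}, $Y_A$ is a blow-up of $M_A$. Moreover, $Q_A\to B_A$ is a $\PP^1$-bundle, and the complement of the section is a torsor under a deformation of $\shN(1)$. The derived direct image of $\shO_B$ on $M$ is $\shO_M$, so this line bundle is $\beta^*\shL_A(2D_{0,A}+2D_{1,A})\boxtimes\shO(1)$, for a deformation $\shL_A$ of $\shL$. By Lemma~\ref{lem uniformization}, $(M_A,\shL_A)$ is uniformized by matrices $\gamma'_i\in\GL_4(A)$.

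We add four groups of arrows and relations. Lemma~\ref{lem tie} is applied once, to all the points which are tied below, and we normalize the uniformization accordingly. We omit the subscript $A$ on scalars.

\smallskip

(a) \emph{The generators, up to scale.} Choose five vectors $v_j\in\Q^4$, any four of them independent, with $[v_j]\in\Omega$. Add their images in $M$ as arrows. Tie the lifting $[v_j]$ to $v_j$, and the lifting $[\gamma_iv_j]$ of the same arrow to $\gamma_iv_j$. This says that $\gamma'_i[v_j]=[\gamma_iv_j]$ for all $j$, that is,
$$
\gamma_i'=\kappa_i\gamma_i,\qquad\kappa_i\in1+m_A .
$$

(b) \emph{The centres.} For each column $\zeta$ of $\ell_i$, $i=0,1$, add the point $z=[\zeta]$ and tie it to $\zeta$. Add an isomorphism $j_z$ from $\PP^1$ onto the fibre $\beta^{-1}(z)\subset Y$, with the relation that $\beta j_z$ is constant with value $z$. The deformed $j_z$ maps into $D_{i,A}$, because $\shO(D_i)$ has degree $-1$ on it. Hence, the centres of $Y_A\to M_A$ are the lines given by the matrices of scalars $\ell_0,\ell_1$, and $j_z$ is an arbitrary deformed parametrization of the fibre over $z_A$.

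\smallskip

(c) \emph{The scales.} Choose $v,v'\in\Q^4$ such that the lines
$$
\varphi(t)=[v+tv'],\qquad\varphi^i(t)=[v'+t\gamma_iv],\quad i=1,\dots,k,
$$
are contained in $\Omega$ and miss the translates of $\ell_0\cup\ell_1$. This is an open condition. By Lemma~\ref{lem lines}, it holds for almost every $v'$, once $[v]\in\Omega$ is not on these translates. Add the lines and tie them to $(v|v')$ and $(v'|\gamma_iv)$. Add the self-map $\rho(t)=t+1/t$ of $\PP^1$, and prescribe its values at $t=1,\dots,5$. Since $\deg\rho^*\Theta_{\PP^1}=4$, this forces $\rho$ to deform trivially. We get arrows $\nu=(\varphi,\rho)$ and $\nu^i=(\varphi^i,\rho)$ from $\PP^1$ to $B$, determined by their projections. They form closed chains: $\nu(\infty)=\nu^i(0)$ and, by (a), $\nu^i(\infty)=\nu(0)$.

The bundle $\shN_A(1)$ has degree $0$ on these curves. So each of them has a unique finite lifting through any finite point over one of its ends. Add an isomorphism $\tau$ from $\PP^1$ onto the fibre of $Q$ over $\nu(0)$, with the relations that $\pi\tau$ is constant with value $\nu(0)$ and that $\tau(\infty)=\sigma\nu(0)$. For $j=0,1$, add finite liftings $\mu_j$ of $\nu$ and $\mu^i_j$ of $\nu^i$, and scalars $b^i_j$, with the relations
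$$
\pi\mu_j=\nu,\qquad\pi\mu^i_j=\nu^i,
$$
$$
\mu_j(0)=\tau(j),\qquad\mu^i_j(0)=\mu_j(\infty),\qquad\mu^i_j(\infty)=\tau(b^i_j).
$$
These deform uniquely, once $\tau$ is deformed, and $b^i_1-b^i_0$ is the monodromy of $\shN_A(1)$ along the $i$-th chain.

Near the chains, a section of $\shN_A(1)$ is a function $f$ on $\C^4\times\C^2$ of bidegree $(-2,1)$. Along $\nu$, it is constant if
$$
f\big(t_0v+t_1v',\,(t_0t_1,\,t_0^2+t_1^2)\big)
$$
is constant, and similarly along $\nu^i$. Thus, transport along the chain preserves the value of $f(\,\cdot\,,(0,1))$ from $v$ to $v'$, and from $v'$ to $\gamma_iv$. The fibres over the two ends are identified by $\gamma'_i=\kappa_i\gamma_i$, so $b^i_1-b^i_0=\kappa_i^{-2}$. By Lemma~\ref{lem staudt}, we impose $b^i_1-b^i_0=1$. Since $\kappa_i\in1+m_A$, this is equivalent to $\kappa_i=1$.

Therefore, $(Y_A,\shN_A)$ is the deformation associated with the scalars $s$.

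\smallskip

(d) \emph{The value of $\Psi_k$.} Add the lines $\ell_0',\ell_1'$ and tie them to their matrices; they lift uniquely to $Y$. Let $j_0,j_1$ be the arrows of (b) given by the first columns of $\ell_0,\ell_1$. Consider the four maps $\PP^1\to B$
$$
(j_0,0),\qquad(j_1,\infty),\qquad(\ell_0',1),\qquad(\ell_1',h).
$$
By Lemma~\ref{lem green}, the class $\eta$ vanishes on them. We add their finite liftings as arrows, with the relations which prescribe their projections to $B$. Over $A$, these liftings are unique if they exist, since $\shN(1)$ has degree $-2$ on the four curves.

By Lemma~\ref{lem green}, the class of the deformed torsor is $l_0\eta_0+l_1\eta_1$, with $l_0,l_1\in H^0(\shO(1))\otimes A$. The first two liftings exist if and only if $l_0$ vanishes at $0$ and $l_1$ vanishes at $\infty$. The class is then $a_{0,A}\,t\,\eta_0+a_{1,A}\,\eta_1$, with $a_{i,A}$ lifting $a_i$. The other two exist if and only if
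$$
a_{0,A}\,\eta_0|_{\ell_0'}+a_{1,A}\,\eta_1|_{\ell_0'}=0,\qquad
a_{0,A}\,h\,\eta_0|_{\ell_1'}+a_{1,A}\,\eta_1|_{\ell_1'}=0 .
$$
The first equation determines $a_{0,A}$ from $a_{1,A}$. By (\ref{eq cross}), the second one then reads $h=\Psi_k(s)$.

\smallskip

We have shown that every deformation of $\dia$ satisfies $h_A=\Psi_k(s_A)$, and that it is isomorphic to the one built from the following data: a lifting $s_A$ of $s^0$, a lifting $a_{1,A}$ of $a_1$, and liftings of the parametrizations $j_z$ and $\tau$ of the fibres. Conversely, all such data give a deformation. Let $A'\to A$ be surjective and let $s_{A'}$ lift $s_A$. Lift $a_{1,A}$ arbitrarily. The resulting torsor over $A'$ restricts to the given one, and the identification is the identity on the closed fibre, because $H^0(B,\shN(1))=0$. The parametrizations lift as well. This proves smoothness.
\end{proof}

\begin{teo}\label{teo universal}
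Let $(Z,x^0)\subset\C^N$ be a germ defined by polynomials with rational coefficients and by finitely many equations $x_{j_0}=\Psi_k(x_{j_1},\dots,x_{j_{16k+32}})$, where $k$ may vary and each argument is admissible at $x^0$. Then $(Z,x^0)$ is, up to smooth factors, the Kuranishi space of a manifold $X$. If there is only one equation of the second kind, $X$ can be chosen of any dimension $n\ge51$.
\end{teo}

\begin{proof}
Take one diagram as in Proposition~\ref{prop graph} for each equation of the second kind, glue these diagrams along $*$, $\PP^1$ and $0,1,\infty$, and add scalars $x_1,\dots,x_N$ with value $x^0$. The deformation functor is smooth over the formal completion of the product of the graphs and of $\C^N$. The germ $Z$ is cut out in this product by polynomial equations over $\Q$, and we impose them by Lemma~\ref{lem staudt}. Smoothness is preserved by base change, so the new functor is smooth over the completion of $(Z,x^0)$. We conclude by Theorem~\ref{teo diagram} and (F1), observing that $3\cdot16+3=51$.
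\end{proof}

\section{Transcendence of Kuranishi spaces}

\subsection{The type of a singularity}

Recall that $f\in\C[[z_1,\dots,z_n]]$ has type $\le d$ if
$$
\operatorname{trdeg}_\C\C(\de^\alpha f\ :\ |\alpha|\le N)=O(N^d)\qquad\text{as }N\to\infty.
$$
A complete local $\C$-algebra has type $\le d$ if it is stably isomorphic to $\C[[z]]/(f_1,\dots,f_m)$, with all $f_i$ of type $\le d$.

\begin{lem}\label{lem closure}
The series of type $\le d$ include the algebraic series and all series in at most $d$ variables. They are closed under sums, products, partial derivatives, substitution, inversion of units, inversion of coordinate changes, and implicit functions.
\end{lem}

\begin{proof}
The first assertion and the case of derivatives are clear. Let $g=(g_1,\dots,g_n)$, with $g(0)=0$. The derivatives of $f\circ g$ of order $\le N$ are polynomials in the $\de^\alpha g_i$ and the $(\de^\alpha f)\circ g$, with $|\alpha|\le N$. The algebra generated by the latter is a quotient of the one generated by the $\de^\alpha f$, so its transcendence degree is not larger. This proves closure under substitution, and hence under sums, products and inverses of units. If $g$ is the inverse of a coordinate change $f$, its derivatives of orders $1,\dots,N$ are rational functions of the $(\de^\alpha f_i)\circ g$, with $|\alpha|\le N$, and the same argument applies. Implicit functions are obtained from inverses and substitutions.
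\end{proof}

\begin{lem}\label{lem whitney}
Let $h\in\C[[u_1,\dots,u_r]]$. Choose constants $c_j$ such that $h_0=h+c_0$ and $h_j=u_j+c_j$, $1\le j\le r$, have distinct constant terms, different from $0$ and $1$. Put
$$
f=xy(y-x)\prod_{j=0}^r(y-h_jx).
$$
If $\C[[x,y,u]]/(f)$ has type $\le d$, then $h$ has type $\le d$.
\end{lem}

\begin{proof}
After adding dummy variables to $u$, we have an isomorphism $\C[[z]]/(f_1,\dots,f_m)\cong\C[[x,y,u]]/(f)$, with the $f_i$ of type $\le d$. If some $f_i$ has a non zero linear part, we eliminate a variable, using Lemma~\ref{lem closure}. So we can assume that both presentations are minimal. Then the isomorphism lifts to an identification $\C[[z]]=\C[[x,y,u]]$ and, by Nakayama's lemma, one of the $f_i$, say $f_1$, is a unit times $f$.

Let $e=r+4$ and $\mathfrak p=(x,y)$. Since $f_1\in\mathfrak p^e$, its derivatives of order $e-1$ with respect to $z$ lie in $\mathfrak p$. The initial form of $f_1$ is a product of $e$ pairwise independent linear forms in $x,y$. Hence two of these derivatives, say $x',y'$, have independent linear parts, and generate $\mathfrak p$. Complete them, by some of the $z_i$, to a coordinate system $(x',y',u')$. By Lemma~\ref{lem closure}, $f_1$ has type $\le d$ in these coordinates too.

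The class of $f_1$ in $\mathfrak p^e/\mathfrak p^{e+1}$ is then a binary form in $x',y'$, whose coefficients in $\C[[u']]$ have type $\le d$. After a constant linear change of $x',y'$, its roots at $u'=0$ are finite and simple. So its roots in $\C[[u']]$, and their cross ratios, have type $\le d$. Cross ratios do not depend on the basis of the free module $\mathfrak p/\mathfrak p^2$. Computing them in the basis $x,y$, we find that $\theta(h_0),\dots,\theta(h_r)$ have type $\le d$, where $\theta$ is the isomorphism $\C[[u]]\cong\C[[z]]/\mathfrak p\cong\C[[u']]$.

Thus, $\theta(u_1),\dots,\theta(u_r)$ and $h(\theta(u_1),\dots,\theta(u_r))$ have type $\le d$. Complete the first $r$ series, by some of the $u'_i$, to a coordinate change. Composing the last series with its inverse, we get $h$.
\end{proof}

\subsection{The type of $\Psi_k$}

\begin{prop}\label{prop transc}
For every $k\ge2$, there is an admissible point at which the Taylor series of $\Psi_k$ does not have type $\le k-1$.
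\end{prop}

\begin{proof}
Fix pairwise disjoint lines $\PP(V_a),\ell_0,\ell_1,\ell'_0,\ell'_1$; the matrix $\ell_0$ will vary in a small ball. For $i=1,\dots,k$, choose $0\ne e_i\in V_{-i}$, and put $\Pi_i=V_i+\C e_i$. No $\Pi_j$ contains $V_{-i}$, because $V_{-i}\cap V_j=0$. So we can choose $e'_i\in V_{-i}$ outside all the $\Pi_j$. Let $g_i=g_i(p,q)$ be the endomorphism of $\C^4$ which is the identity on $V_i$, with $g_ie_i=pe_i$ and $g_ie_i'=qe_i'$. We restrict $\Psi_k$ to the family
$$
\gamma_i=\lambda_i^{-1/2}g_i(p,q),
$$
and we obtain a function $\Psi$ of $\lambda=(\lambda_1,\dots,\lambda_k)$, $p$, $q$ and $\ell_0$.

\smallskip

\emph{Step 1: continuation to $q=0$.} Put $T_i=\wedge^2g_i$, $T_{-i}=pq\wedge^2g_i^{-1}$ and $\lambda_{-i}=pq/\lambda_i$. Then $\wedge^2\gamma_a=T_a/\lambda_a$, and all $T_a$ are polynomial in $p,q$. Denote by $\hat\ell$ the wedge product of the columns of a matrix $\ell$, and identify $\wedge^4\C^4$ with $\C$. We have
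\begin{equation}\label{eq series}
G(\ell_i,\ell_j')=\sum\frac{\lambda_{a_1}\cdots\lambda_{a_N}}{\hat\ell_i\wedge T_{a_1}\cdots T_{a_N}\hat\ell_j'},
\end{equation}
where the sum is over all reduced words.

For $p=q=0$, the operator $T_a$ has image $\wedge^2V_a$, and it kills exactly those lines which meet $\PP(V_{-a})$. Choose small compact neighbourhoods $\mathcal U_a$ of $V_a$ in the Grassmannian, such that the lines of $\mathcal U_a$ miss the four given lines and the lines of the other $\mathcal U_b$. By continuity, if $p,q$ are small, $T_a$ maps $\ell_0'$, $\ell_1'$ and all $\mathcal U_b$, $b\ne-a$, into $\mathcal U_a$, and it is uniformly bounded below on the corresponding unit vectors. So the denominators in (\ref{eq series}) have modulus at least $c^{N+1}$, for some $c>0$. Hence, for small $\delta$, the four series converge uniformly, and are dominated by their first terms, on
$$
\Delta=\{\,|p|,|q|<\delta,\quad0<|\lambda_i|<\delta,\quad|pq|<\delta|\lambda_i|\,\}.
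$$
So $\Psi$ is holomorphic on the product of $\Delta$ and of the ball of the $\ell_0$. The set $\Delta$ is connected, since it retracts onto its slice $q=0$. For small $\epsi$, it contains the point $p=q=\lambda_1=\dots=\lambda_k=\epsi^2$. Here $\gamma_i=\epsi^{-1}\oplus\epsi$, so this point is admissible.

Suppose that $\Psi_k$ has type $\le k-1$ at this point. By Lemma~\ref{lem closure}, so does $\Psi$. The $\binom{N+k}k$ derivatives $\de_\lambda^\alpha\Psi$, $|\alpha|\le N$, are then algebraically dependent for large $N$, that is,
\begin{equation}\label{eq pde}
\Phi\big((\de_\lambda^\alpha\Psi)_\alpha\big)=0
\end{equation}
for a non zero polynomial $\Phi$ with constant coefficients. By analytic continuation, (\ref{eq pde}) holds for $q=0$ and for a fixed $p\ne0$, as we assume from now on.

\smallskip

\emph{Step 2: the poles of the coefficients.} Now $\lambda_{-i}=0$, and only the words $w=i_1\cdots i_N$ in the positive letters contribute to (\ref{eq series}). Put $g_w=g_{i_1}\cdots g_{i_N}$. The map $g_i$ has image $\Pi_i$ and kernel $\C e_i'$.

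We claim that the lines $g_w\ell'_j$ are distinct, for distinct pairs $(w,j)$. If one of two words is empty, or if their first letters differ, the two lines are even disjoint. Otherwise, they are $g_i\xi$ and $g_i\xi'$, where $\xi\ne\xi'$ by induction. If $g_i\xi=g_i\xi'$, then $\xi$ and $\xi'$ span a plane through $[e_i']$. In particular they meet, so their words begin with the same letter $i'$, and this plane is $\PP(\Pi_{i'})$. This contradicts the choice of $e'_i$, and proves the claim.

Therefore, the polynomials $d_{w,j}=\det(\ell_0|g_w\ell_j')$ in the entries of $\ell_0$ are pairwise non proportional. They are quadrics of rank $4$, hence irreducible. Let $n(w)\in\mathbb N^k$ count the occurrences of each letter in $w$. We have
$$
\Psi=\sum_{n\in\mathbb N^k}\psi_n\lambda^n=U(\lambda)\cdot\Big(\sum_w\frac{\lambda^{n(w)}}{d_{w,0}}\Big)\Big(\sum_w\frac{\lambda^{n(w)}}{d_{w,1}}\Big)^{-1},
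$$
where $U\in\C[[\lambda]]$ is a unit, and the $\psi_n$ lie in the field $K=\C(\ell_0)$. Order $\Z^k$ by the sum $|n|$ of the entries, and then lexicographically. The formula shows that, if $n(w)=n$, then $\psi_n$ has a pole along $d_{w,0}=0$, while no $\psi_{n'}$ with $n'<n$ has a pole there.

\smallskip

\emph{Step 3: a recursion.} We adapt a classical argument of Hurwitz \cite{Hu}. Take a non zero $\Phi$ of minimal degree for which (\ref{eq pde}) holds in $K[[\lambda]]$, and let $r$ be its order. By minimality, the linearization
$$
\mathfrak L=\sum_\alpha\frac{\de\Phi}{\de y_\alpha}(\Psi)\,\de_\lambda^\alpha
$$
is a non zero operator. Write $\mathfrak L\lambda^n=\sum_mP_m(n)\lambda^{n+m}$, where $m\in\Z^k$, $m_i\ge-r$ and $P_m\in K[n_1,\dots,n_k]$. Let $m$ be the smallest index with $P_m\ne0$.

Given $n$, write $\Psi=\Psi^-+\Psi^+$, with $\Psi^-=\sum_{n'<n}\psi_{n'}\lambda^{n'}$. Taylor's formula gives $\Phi(\Psi^-)=-\mathfrak L\Psi^+$, modulo terms of degree at least $2(|n|-r)$. If $|n|>2r+|m|$, comparing the coefficients of $\lambda^{n+m}$, we obtain
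$$
P_m(n)\,\psi_n\in\C[\psi_{n'}\ :\ n'<n].
$$
Let $P\in\C[n,\ell_0]$ be the non zero polynomial obtained from $P_m$ by clearing denominators. By Step 2, $P(n,\cdot)$ is divisible by $d_{w,0}$ for every $w$ with $n(w)=n$. If all $n_i$ are positive, there are at least $|n|$ such words, because $k\ge2$. Since the degree of $P(n,\cdot)$ is bounded, it vanishes identically whenever all $n_i$ are large. Thus $P=0$, a contradiction.
\end{proof}

\begin{teo}\label{teo main}
For every $d\ge0$ and $n\ge51$, there exists a manifold $X$ of dimension $n$ such that the hull of $\Def_X$ does not have type $\le d$.
\end{teo}

\begin{proof}
Let $k=\max(2,d+1)$, and let $s^0$ be the point given by Proposition~\ref{prop transc}. Choose integers $c_j$ such that the numbers $0$, $1$, $\Psi_k(s^0)+c_0$ and $s_j^0+c_j$ are all distinct. Consider the germ, at $x=y=0$ and $s=s^0$, defined by
$$
h=\Psi_k(s),\qquad xy(y-x)\big(y-(h+c_0)x\big)\prod_{j=1}^{16k+32}\big(y-(s_j+c_j)x\big)=0 .
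$$
By Theorem~\ref{teo universal}, its completed local ring is stably isomorphic to the hull of $\Def_X$, for a manifold $X$ of dimension $n$. If it had type $\le d$, then, by Lemma~\ref{lem whitney}, $\Psi_k$ would have type $\le d\le k-1$ at $s^0$.
\end{proof}

\begin{oss}
Any finite set of power series consists of series of type $\le d$, for some $d$. By Lemma~\ref{lem closure}, there is therefore a Kuranishi space which cannot be defined by means of these series and of differentially algebraic ones, using the operations of that lemma. This applies, for instance, to the equations of any finite collection of Kuranishi spaces.
\end{oss}

\begin{cor}\label{cor Linf}
Let $X$ be as in Theorem~\ref{teo main}, and let $L$ be an $L_\infty$-algebra with $\dim L^1<\infty$ and $\Def_L\cong\Def_X$. Then some component of the Maurer-Cartan equation of $L$ does not have type $\le d$. In particular, $L$ has infinitely many non zero brackets, and it is not a DGLA.
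\end{cor}

\begin{proof}
The functor $\MC_L$ is pro-represented by the quotient of the ring of formal functions on $L^1$ by the components of the Maurer-Cartan equation, finitely many of which generate the ideal. The projection $\MC_L\to\Def_L$ is smooth, so we can apply (F1) and Theorem~\ref{teo main}. If $L$ had finitely many non zero brackets, these components would be polynomials.
\end{proof}

\end{document}
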